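\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\thalf}{\tfrac12}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sm}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The Weyl bound for twisted $L$-functions of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weyl bound for $L(\frac12,f\times\chi)$, where $f$ has level $q$ and $\chi$ has squarefree modulus $r$ prime to $q$, in the whole range $q\le r^4$, provided that $qr$ has only small prime factors. The Ramanujan conjecture is not assumed. The same theorem gives the Weyl bound in the level aspect for a new class of untwisted forms. When $q\le r(1+|t|)$ we treat arbitrary levels, at the point $\frac12+it$.
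\end{abstract}

\maketitle

\section{Introduction}

An $L$-function of analytic conductor $C$ is $O(C^{\frac14+\epsilon})$ on the critical line, and the subconvexity problem asks for a smaller exponent. Progress is customarily measured against the exponents $\frac3{16}$ of Burgess and $\frac16$ of Weyl. We study this problem for $L(\frac12+it,f\times\chi)$, where $f$ is a newform of level $q$ and $\chi$ is a primitive Dirichlet character of modulus $r$, with $(q,r)=1$. The conductor is then
\[
C=qr^2T^2,\qquad T=1+|t|.
\]

When $f$ is fixed, the Weyl bound is known in the $t$ aspect by Good \cite{goo}, for real $\chi$ by Conrey and Iwaniec \cite{coniwa} and Petrow and Young \cite{petyou}, and for high prime powers $r$ by Blomer and Mili\'cevi\'c \cite{blomil}. For general $\chi$ there is the Burgess bound \cite{byk,blohar}. Without a twist, the Weyl bound has been obtained for levels which are essentially squares \cite{hpy}, and for simple supercuspidal ramification \cite{yan3}. Bounds valid for all levels are much weaker. Yang \cite{yan2} has the exponent $\frac14-\frac1{120}$ in general, and about $0.217$ for fixed central character.

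Less is known when $q$ and $r$ grow together. Khan \cite{kha1} proved the bound $C^\epsilon(q^{1/2}+r^{1/2})$ at the central point for prime $q$ and $r$, and Yang \cite{yan1} extended it to all $q$ and $r$. This has Weyl strength only when $q$ and $r$ are about equal. A fourth moment later gave Khan \cite{kha2} an instance of the Burgess bound. Our main result replaces the single Weyl point $q\approx r$ by the whole interval $1\le q\le r^4$, for moduli without large prime factors.

\begin{theorem}\label{main}
Let $f$ be a holomorphic newform of weight $k\ge2$, level $q$ and trivial nebentypus. Let $\chi$ be a primitive character of squarefree modulus $r\ge1$, with $(q,r)=1$. Let $P\ge2$ be an upper bound for the primes dividing $qr$, and put $q_*=\prod_{p^2\| q}p$ and $C=qr^2$. Then
\[
L(\thalf,f\times\chi)\ll_{k,\epsilon}PC^{\epsilon}\Big(C^{\frac16}+(q/q_*)^{\frac14}\Big).
\]
\end{theorem}

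Suppose that $P\le C^\epsilon$. For each fixed $\epsilon$ this holds for a positive proportion of pairs $(q,r)$. We then get the Weyl bound whenever $q\le q_*^3r^4$, and the Burgess bound or better whenever $q\le r^6$. The case $r=1$ is allowed. It gives
\[
L(\thalf,f)\ll q^{\frac16+\epsilon}
\]
for every $f$ of smooth cubefree level $q=q_1q_*^2$ with $q_1\le q^{1/3}$, whether or not $f$ is a twist of a form of lower level.

In the lower part of the range we need no assumption on the level.

\begin{theorem}\label{second}
Let $f$ be a holomorphic newform of weight $k\ge2$, any level $q$ and any nebentypus. Let $\chi$ be as in Theorem \ref{main}, and let $P\ge2$ be an upper bound for the primes dividing $r$. For all real $t$,
\[
L(\thalf+it,f\times\chi)\ll_{k,\epsilon}C^\epsilon\big(P^{\frac14}C^{\frac16}+q^{\frac12}\big).
\]
\end{theorem}

\noindent For smooth $r$, including $r=1$, this is the Weyl bound for all $q\le rT$. Neither theorem gives anything new for an untwisted form of squarefree level, or for a fixed form twisted at the central point by a character of prime modulus. Both are consequences of the following estimates.

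\begin{theorem}\label{engine}
Let $r=r_1r_2$.

\emph{(a)} In the setting of Theorem \ref{main}, let $q_2\mid q_*$ and $F=qr_1/q_2$. If $F\ge C^{2/3}$, then
\[
|L(\thalf,f\times\chi)|^4\ll_{k,\epsilon}C^\epsilon P^2F.
\]

\emph{(b)} In the setting of Theorem \ref{second}, let $1\le M\le T^{1/2}$ and $F=qr_1M^2$. Then
\[
|L(\thalf+it,f\times\chi)|^2\ll_{k,\epsilon}C^\epsilon\big(F+(C/F)^{\frac12}\big).
\]
\end{theorem}

In (b), $F$ moves from $q$ to $qrT$ without jumping by a factor greater than $P$. If $q\le rT$ we can therefore arrange $C^{1/3}/P\le F\le C^{1/3}$, and otherwise we take $F=q$. This gives Theorem \ref{second}, and with it Theorem \ref{main} for $q\le r$. In (a), $F$ moves in the same way from $q/q_*$ to $qr$, and $qr\ge C^{2/3}$ when $q\ge r$. The least admissible $F$ gives the rest of Theorem \ref{main}.

We describe the proof of (a). Following Bernstein and Reznikov \cite{berrez} and Michel and Venkatesh \cite{micven}, we write the square of the $L$-value as a triple product period and remove $f$ by the Cauchy--Schwarz inequality. Spectrally, this is a fourth moment over a family of size $F$. The use of $r_1$ to enlarge the family is due to Bykovski\u\i\ \cite{byk}. In the reciprocity formula of Blomer and Khan \cite{blokha} for such a moment, the dual side contains the $q$-th Hecke eigenvalues of Maass forms. Bounding these individually loses a factor $q^{7/64}$, and with it the Weyl exponent.

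The main new ingredient is Lemma \ref{matrix}, which avoids this loss. We arrange the values of a lattice sum at Hecke points into a matrix $\mathcal M$. Enlarging the set of rows applies a Hecke operator to $\mathcal M^*\mathcal M$, and enlarging the set of columns applies one to $\mathcal M\mathcal M^*$. These two matrices have the same norm. If the two operations are alternated in small steps, the known spectral gap yields the optimal bound. This is where the smoothness of $q$ is used. The argument is related to the induction by which Deshouillers and Iwaniec \cite[Theorem 6]{desiwa} treat exceptional eigenvalues on average over the level. We also need a character sum estimate, Lemma \ref{local}, of the kind met in \cite{coniwa,hpy,yan2}. Part (b) is a geometric version of the second moment estimates of \cite{byk,kha1,yan1}, with an additional free parameter $M$.

The value of $\epsilon>0$ may change from line to line, and implied constants may depend on $k$ and $\epsilon$. We write $A\lle B$ for $A\ll C^\epsilon B$.

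\section{Preliminaries}

Put $G=SL_2(\R)$, $\bn(x)=\sm1x01$, $\bar\bn(x)=\sm10x1$ and $\ba(y)=\sm y001$. Functions on $G$ are extended to $GL_2^+(\R)$ by invariance under positive scalars. Vectors are rows, and $\binom uv$ is the matrix with rows $u,v$. We write $\E$ for an average with respect to an invariant probability measure, and $\psi(n)=\#\mathbb P^1(\Z/n\Z)$. The Hilbert--Schmidt norm of a matrix is $\|\cdot\|$.

\subsection{Modular forms}

Let $\lambda(n)\ll n^\epsilon$ be the normalized Hecke eigenvalues of $f$, and let $\pi$ be the space of smooth vectors in the representation of $G$ generated by $f$. By the theory of the Kirillov model \cite{jaclan}, for each $W\in C_c^\infty(0,\infty)$ there is $\phi_W\in\pi$ with
\[
\phi_W(\bn(x)\ba(y))=\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}W(ny)e(nx).
\]
The generator of $\ba$ acts on $W$ as $H=y\frac d{dy}$. The generator $\bar N$ of $\bar\bn$ acts as a constant multiple of $y^{-1}(H^2-H+\frac k2(1-\frac k2))$. The map from the Kirillov model to $\pi$ is a multiple of an isometry, and the Rankin--Selberg bound for the Petersson norm of $f$ gives
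\begin{equation}\label{norm}
\E|\phi_W|^2\lle\int_0^\infty|W(y)|^2\frac{dy}y .
\end{equation}

A \emph{pair of level $q$} is a pair of lattices $L_1\supset L_2$ in $\R^2$ with cyclic quotient of order $q$. For trivial nebentypus we view $\phi\in\pi$ as a function of such pairs, by letting $\binom uv$ correspond to $(\Z u+\Z v,\Z qu+\Z v)$.

\begin{lemma}\label{hecke}
Suppose that the nebentypus is trivial, $\phi\in\pi$, $n\ge1$ and $\det\binom uv>0$. The sum of $\phi(L_1,L_2)$ over all pairs of level $q$ with $u\in L_1$, $v\in L_2$ and $[L_1:\Z u+\Z v]=n$ equals $\sqrt n\lambda(n)\phi\binom uv$.
\end{lemma}

\proof
Let $R_n$ be the set of integer matrices $\sm abcd$ of determinant $n$ with $q\mid c$. The pairs correspond to $\gamma^{-1}\binom uv$ with $\gamma\in R_n/\Gamma_0(q)$. Passing to adjugates, the sum is $\sum_{\gamma\in\Gamma_0(q)\backslash R_n}\phi(\gamma\binom uv)$. The terms with $(a,q)=1$ form the usual Hecke operator. If $p\mid e\mid q$, the set of $\gamma$ with $e\mid a$ is stable on the left under $\Gamma_0(q/p)$. It contributes nothing, because a newform has trace zero to level $q/p$. Inclusion-exclusion finishes the proof.
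\endproof

\subsection{Approximate functional equation}

Let $V$ be smooth and supported in $[\frac14,4]$, with $V^{(j)}\ll_j1$. Suppose that its Mellin transform satisfies $|\widehat V(0)|\gg1$. Put
\[
S_V(N)=\sum_{n\ge1}\frac{\lambda(n)\chi(n)}{n^{1/2+it}}V\Big(\frac nN\Big).
\]
Estimating trivially, or using the functional equation on the line $\Re s=0$, we have
\begin{equation}\label{triv}
S_V(N)\lle\min(N,C/N)^{\frac12}.
\end{equation}

\begin{lemma}\label{afe}
We have $L(\frac12+it,f\times\chi)\lle1+\max_{N\le C^{1/2+\epsilon}}|S_V(N)|$.
\end{lemma}

\proof
Run the proof of \cite[Theorem 5.3]{iwakow} with the test function $\mathcal G(z)=e^{z^2}\widehat V(z)\overline{\widehat V(-\bar z)}/|\widehat V(0)|^2$. Since $\mathcal G(-z)=\overline{\mathcal G(\bar z)}$, the two resulting sums have the same modulus. Because of the factor $\widehat V(z)$, the first is $\int_0^\infty S_V(N)u(N/\sqrt C)\frac{dN}N$, where $u(x)\ll_Ax^{-A}$ for every $A>0$.
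\endproof

\subsection{Averages over lattices}

We use three standard facts.

(L1) A lattice of covolume $D$ has $O(1+\rho^2/D)$ primitive vectors of length at most $\rho$.

(L2) Let $c$ be a function on the primitive elements of $(\Z/Q\Z)^2$, and let $\beta\in C_c^\infty(\R^2\setminus\{0\})$. The function $g\mapsto\sum_{v}c(v)\beta(vg)$ on $\Gamma(Q)\backslash G$, where $v\in\Z^2$ is primitive, has mean $\zeta(2)^{-1}(\E c)\int\beta$ and variance $O(\E|c|^2\int|\beta|^2)$, uniformly in $Q$. This is the inner product formula for incomplete Eisenstein series, since the scattering operator is unitary and the only residual forms are the constants \cite{geljac}.

(L3) Consider unimodular lattices $\Lambda$ together with a basis of $\Lambda/m\Lambda$. They form a finite union of copies of $\Gamma(m)\backslash G$. For $(\ell,m)=1$, let $T_\ell$ average over the $\psi(\ell)$ rescaled sublattices with cyclic quotient of order $\ell$. Let $\Theta$ be square integrable and matrix valued, and let $\Theta^0$ be its mean on each component. The bound of Kim and Sarnak \cite{kim} gives, uniformly in $m$,
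\[
\E\|T_\ell\Theta\|^2\ll\E\|\Theta^0\|^2+\ell^{-\frac34}\,\E\|\Theta\|^2 .
\]

\subsection{A matrix of lattice sums}\label{secmatrix}

Here $P$ is as in Theorem \ref{main}. A dash on a sum over a lattice $L$ restricts it to vectors which do not lie in $pL$ for any prime $p\nmid qr$. This condition is unchanged on passing to a sublattice whose index divides a power of $qr$.

Let $s\in\{1,r\}$, and let $\nu$ be a character modulo $s$, not necessarily primitive. Let $\beta$ be smooth, bounded by $1$ and supported in a fixed annulus, and let $Y\ge C^{-\epsilon}$. Suppose that $s\mid Q\mid(qr)^\infty$ and $Q\le C^{O(1)}$. For a unimodular lattice $\Lambda$ and a primitive $\xi\in\Lambda/Q\Lambda$, put $\Lambda_\xi=\Z\xi+Q\Lambda$. For $v\in\Lambda_\xi$, let $v/\xi$ be the residue class $j$ such that $v\equiv j\xi$. Define
\begin{equation}\label{entry}
\theta(\Lambda,\xi)=Y\sideset{}{'}\sum_{v\in\Lambda_\xi}\nu(v/\xi)\,\beta\Big(\frac{Yv}{\sqrt Q}\Big)-\theta_0,
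\end{equation}
where $\theta_0$ is chosen to make the mean zero. The sum depends only on the lattice $Q^{-1/2}\Lambda_\xi$ and its surjection $v\mapsto v/\xi$ onto $\Z/s\Z$. Since $G$ acts transitively on such data, $\theta_0$ does not depend on $Q$ or $\xi$. It vanishes unless $\nu$ is principal.

Let $Q=nm$ with $(n,m)=1$. Fix a basis of $\Lambda/Q\Lambda$, and generators for the lines modulo each prime power $p^e\|Q$. The numbers \eqref{entry} then form a matrix $\mathcal M=\mathcal M_{n,m}$, with rows indexed by $\mathbb P^1(\Z/n\Z)$ and columns by $\mathbb P^1(\Z/m\Z)$. Other choices only permute the rows and columns and multiply them by phases. Put
\[
\Delta(n,m)=\frac{\E\|\mathcal M^*\mathcal M\|^2}{nm}=\frac{\E\|\mathcal M\mathcal M^*\|^2}{nm}.
\]
For independent Gaussian entries this would be of size $n+m$.

\begin{lemma}\label{matrix}
We have $\Delta(n,m)\lle P\big(n+m+Y^2+s^{\frac23}(nm)^{\frac13}\big)$.
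\end{lemma}

\proof
\emph{Step 1: two direct estimates.} Write $v=jv_0$, with $v_0$ primitive in $\Lambda$. Then $j\mid(qr)^\infty$, and we may assume $(j,s)=1$. Let $e_1=(j,n)$, $e_2=(j,m)$ and $e=e_1e_2$. The condition $v\in\Lambda_\xi$ says that $v_0$ lies on the line $\xi$ modulo $nm/e$. Hence the terms with a given $j$ form a matrix obtained by repeating the rows and columns of a $\psi(n/e_1)\times\psi(m/e_2)$ matrix $\mathcal M^{(j)}$. The repetition multiplies singular values by $\lle e^{1/2}$. Note that
\begin{equation}\label{jsum}
\sum_{j\mid(qr)^\infty}(e/j)^{\frac12}\lle1.
\end{equation}

Let $\sum_\xi|c_\xi|^2=1$. By (L2), the terms with a given $j$ in $\sum_\xi c_\xi\theta(\Lambda,\xi)$ have variance $\lle e\cdot\frac e{nm}\cdot\frac{nm}{j^2}$. By \eqref{jsum}, on every component we have
\begin{equation}\label{var}
\E\Big|\sum_\xi c_\xi\,\theta(\Lambda,\xi)\Big|^2\lle1.
\end{equation}

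Each $v_0$ occurs in one entry of $\mathcal M^{(j)}$ and has length $\ll\sqrt{nm}/(Yj)$. By (L1), each row involves $O(1+m/Y^2)$ vectors, each column $O(1+n/Y^2)$, and each entry $\lle1$. By Schur's test, the squared operator norm of $\mathcal M^{(j)}$ is $\ll Y^2(1+n/Y^2)(1+m/Y^2)$. The formula for the mean in (L2) gives $\E\|\mathcal M^{(j)}\|^2\lle nm/j^2$. Now $(\E\|\mathcal M^*\mathcal M\|^2)^{1/4}$ is a norm, and subtracting the mean at most doubles it. Using \eqref{jsum} again, we get
\begin{equation}\label{base}
\Delta(n,m)\lle Y^2+n+m+\frac{nm}{Y^2}.
\end{equation}

\emph{Step 2: recursion.} Let $\ell\mid(qr)^\infty$ with $(\ell,m)=1$. A row $\xi$ of $\mathcal M_{n\ell,m}(\Lambda)$ is, up to a phase, a row of $\mathcal M_{n,m}(\ell^{-1/2}\Lambda')$, where $\Lambda'=\Z\xi+\ell\Lambda$. This correspondence is injective. With $\Theta=\mathcal M_{n,m}^*\mathcal M_{n,m}$, we therefore have
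\[
0\le\mathcal M_{n\ell,m}^*\mathcal M_{n\ell,m}\le\psi(\ell)\,T_\ell\Theta
\]
as Hermitian matrices. The matrix $\Theta$ depends only on $\Lambda$ and the basis modulo $m$. By \eqref{var}, $\Theta^0$ has operator norm $\lle n$, so $\|\Theta^0\|^2\lle n^2m$. Thus (L3) gives
\begin{equation}\label{rec}
\Delta(n\ell,m)\ll C^\epsilon n\ell+\ell^{\frac13}\Delta(n,m).
\end{equation}
The same holds with rows and columns exchanged.

\emph{Step 3: iteration.} We may assume that $P\ge C^\epsilon$ and, by \eqref{base}, that $n+m>Y^2$. Split $n/(n,s)$ and $m/(m,s)$ into $O_\epsilon(1)$ factors, each at most $P$. Starting from $(n,m)$, remove these factors one at a time, to produce pairs $(n_i,m_i)=(n/a_i,m/b_i)$. Remove a factor from $n_i$ if $a_i\le b_i$ and from $m_i$ otherwise, unless the chosen side has no factors left, in which case use the other side.

Stop when $n_i+m_i\le Y^2$ or $n_im_i=s$. By \eqref{base}, at that point $\Delta\lle Y^2$ or $\Delta\lle Y^2+s$, respectively. At all earlier points $Y^2<n_i+m_i$. Iterating \eqref{rec}, we obtain
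\[
\Delta(n,m)\lle s\Big(\frac{nm}s\Big)^{\frac13}+P^{\frac13}\max_i\,(n_i+m_i)(a_ib_i)^{\frac13}.
\]
If $n_i=(n,s)$, then $n_i(a_ib_i)^{1/3}\le s(nm/s)^{1/3}$. Otherwise $b_i\le Pa_i$, so that $n_i(a_ib_i)^{1/3}\le P^{1/3}n$. The terms with $m_i$ are symmetric.
\endproof

\section{Proof of Theorem \ref{engine}(a)}

Put
\[
q=q_1q_2^2,\qquad h=q_2r_1,\qquad J=hr_2^2 .
\]
Then $F=q_1h$ and $C=FJ$, and the hypothesis says that $q_1\ge Jr_2^2$. Fix $V$ and write $S=S_V$. By Lemma \ref{afe} and \eqref{triv}, it suffices to prove
\begin{equation}\label{goal}
S(N)^2\lle PF^{\frac12}\qquad\text{for }J>1,\quad F^{\frac12}\le N\le C^{\frac12+\epsilon}.
\end{equation}

\subsection{Local weights}

Let $(L_1,L_2)$ be a pair of level $q_1$ with $L_1$ unimodular. The two lattices agree at every prime $p\mid J$. Write $[u,v]=\det\binom uv$, and let $\chi_p$ be the component of $\chi$ at $p$. For each $p\mid J$ we define a finite set $\mathcal X_p$ and weights $w_x(u,v)$ for $x\in\mathcal X_p$.

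(i) For $p\mid r_2$, the set $\mathcal X_p$ is a point. Put $w_x(u,v)=\overline{\chi_p}(a)\chi_p([u,v]/p)$ if $u\equiv av\not\equiv0$ modulo $pL_1$, and $w_x(u,v)=0$ otherwise.

(ii) For $p\mid r_1$, let $\mathcal X_p$ be the set of lines in $L_1/pL_1$. Put
\[
w_x(u,v)=\chi_p([u,v])\,\chi_p([v,x])\,\overline{\chi_p}([u,x]).
\]

(iii) For $p\mid q_2$, let $\mathcal X_p$ be the set of ordered pairs $x=(x_1,x_2)$ of distinct lines in $L_1/pL_1$. Let $g_x\in PGL_2(\Fp)$ have rows spanning these lines. The local newvector of $f$ has level $p^2$, so a translate $e_0$ of it is fixed by all matrices which are diagonal modulo $p$. Since the newvector is unique \cite{cas}, $e_0$ generates an irreducible representation $\sigma_p$ of $PGL_2(\Fp)$, in which it spans the vectors fixed by the diagonal torus. No nonzero vector of $\sigma_p$ is fixed by a Borel subgroup. Normalize $e_0$ to have length $1$, and let $\omega(g)=\langle\sigma_p(g)e_0,e_0\rangle$. Put $w_x(u,v)=\sqrt p\,\omega(\binom uvg_x^{-1})$ if $p\nmid[u,v]$, and $w_x(u,v)=0$ otherwise.

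In every case $w_x(au,bv)=\chi_p^2(b)w_x(u,v)$ for $p\nmid ab$, and $w_x(u,v)=0$ if $u$ or $v$ is divisible by $p$. Let $\xi,\zeta$ run over generators of the lines modulo $p^2$ in case (i), and modulo $p$ in the other cases. Then
\begin{equation}\label{zero}
\sum_\xi w_x(\xi,\zeta)=0,\qquad\text{and}\qquad\sum_\zeta w_x(\xi,\zeta)=0\ \text{ if }\chi_p^2=1.
\end{equation}
This is orthogonality of characters in (i) and (ii), and the absence of Borel-fixed vectors in (iii). In (i), the sum over the $p$ lines above any one line modulo $p$ already vanishes.

\begin{lemma}\label{local}
Let $\mathcal K_p$ be the matrix with rows $(\xi,\xi')$, columns $(\zeta,\zeta')$ and entries $\E_x\,w_x(\xi,\zeta)\overline{w_x(\xi',\zeta')}$. In case \emph{(i)} its operator norm is $p$. In cases \emph{(ii)} and \emph{(iii)}, the matrix $\mathcal K_p-\delta_{\xi=\xi'}\delta_{\zeta=\zeta'}$ has operator norm $O(\sqrt p)$.
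\end{lemma}

We prove this in Section \ref{seclocal}. From now on $x=(x_p)_{p\mid J}$, and $w_x$ is the product of the local weights.

\subsection{The square of $S(N)$ as a period}

Given $x$, modify $(L_1,L_2)$ at the primes dividing $h$. At $p\mid r_1$, replace both lattices by the index $p$ sublattice given by $x_p$. At $p\mid q_2$, replace $L_1$ by the sublattice given by $x_1$, and $L_2$ by $p$ times the sublattice given by $x_2$. The result is a pair of level $q$, and we write $\phi_x$ for the value of $\phi\in\pi$ there. We have $\E|\phi_x|^2=\E|\phi|^2$. For $p\mid q_2$, the function $x_p\mapsto\phi_x$ is a matrix coefficient of the self-dual representation $\sigma_p$. Schur orthogonality gives
\begin{equation}\label{schur}
\E_{x_p}\,w_{x_p}(u,v)\phi_x=\frac{\sqrt p}{\dim\sigma_p}\,\phi_x\big|_{x_p=(u,v)}\qquad\text{for }p\nmid[u,v].
\end{equation}

By \cite{dixmal}, $\phi_V$ is a finite sum of vectors $\int_G\kappa(g)\phi(\,\cdot\,g)\,dg$ with $\kappa\in C_c^\infty(G)$ and $\phi\in\pi$. In the Kirillov model this decomposition depends only on $V$ and $k$, so $\E|\phi|^2\lle1$. We leave the finite sum out of the notation. Define $\Phi\in C_c^\infty(GL_2^+(\R))$ by $\Phi(\sqrt\delta g)=\delta^{-1}V(\delta)\kappa(g)$ for $g\in G$. For $U_1,U_2>0$ put
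\[
\Psi=\sum_{u\in L_1}\sum_{v\in L_2}w_x(u,v)\,\Phi\binom{u/U_1}{v/U_2}.
\]

\begin{lemma}\label{period}
Averaging over $(L_1,L_2)$ and $x$, we have
\[
\E\,\Psi\phi_x=\mathfrak c\,N_1S(N_1)S(N_2),\qquad N_1=\frac{U_1U_2}{r_2},\quad N_2=\frac{q_2rU_2}{U_1}.
\]
Here $\mathfrak c$ does not depend on $U_1,U_2$, and $|\mathfrak c|^{-1}\lle q_1(h/r_2)^{1/2}$.
\end{lemma}

\proof
Only terms with $[u,v]=r_2n$ and $(n,q_2r)=1$ occur. Apply \eqref{schur} and unfold. For each $n$ we get $\vol(\Gamma_0(q_1)\backslash G)^{-1}$ times an integral over the matrices $z=\binom uv$ of determinant $r_2n$. The integrand is a sum over the pairs with $u\in L_1$ and $v\in L_2$, and over $x_p$ for $p\mid r_1$.

For each nonzero term there is a unique unit $c$ modulo $r$ such that $u'=(u+q_2cv)/r_2$ lies in $L_1$ and spans $x_p$ for all $p\mid r_1$. The product of the weights (i) and (ii) is $\chi(n)\overline\chi(c)$, times a constant phase. The modified pair is one of those in Lemma \ref{hecke}, for the vectors $u',hv$ and the index $n$. For fixed $c$, each such pair arises exactly once. Indeed the original and modified pairs agree away from $q_2r$, while at the primes dividing $q_2r$ both are determined by $u'$ and $v$. Since $\lambda(n)=0$ when $(n,q_2)>1$, the integrand is a constant times
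\[
\sqrt n\lambda(n)\chi(n)\,\Phi\binom{u/U_1}{v/U_2}\sum_{c\bmod r}\overline\chi(c)\,\phi\Big(\bn\Big(\frac cr\Big)\ba\Big(\frac1{q_2r}\Big)z\Big).
\]
Put $z=\sqrt{n/N_1}\sm{U_1}00{U_2}g$. Integrating over $g\in G$ replaces $\phi$ by $\phi_V$, and
\[
\sum_{c\bmod r}\overline\chi(c)\,\phi_V\big(\bn(c/r)\ba(1/N_2)\big)=\tau(\overline\chi)S(N_2).
\]
The sum over $n$ is $N_1S(N_1)$. Finally, $|\mathfrak c|\asymp\frac{\sqrt r}{\psi(q_1r_1)}\prod_{p\mid q_2}\frac{\sqrt p}{\dim\sigma_p}$, and $\dim\sigma_p\le p+1$.
\endproof

Take $U_1=\sqrt J$ and $U_2=N/\sqrt h$, so that $N_1=N_2=N$. Let $j_1,j_2$ be the largest integers prime to $qr$ with $u\in j_1L_1$ and $v\in j_2L_2$. Let $\Psi^\flat$ be the part of $\Psi$ in which
\[
j_1\le K_1:=\sqrt J,\qquad j_2\le K_2:=N/\sqrt F .
\]
We have $\delta_{j\le K_i}=\sum_{\ell\mid j}c_i(\ell)$, where $c_i(1)=1$, $c_i(\ell)=0$ for $1<\ell\le K_i$, and $c_i(\ell)\ll\ell^\epsilon$. Lemma \ref{period}, with $U_i/\ell_i$ in place of $U_i$, gives
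\[
\E\,\Psi^\flat\phi_x=\mathfrak c\,N\sum_{(\ell_1\ell_2,qr)=1}\frac{c_1(\ell_1)c_2(\ell_2)\chi^2(\ell_2)}{\ell_1\ell_2}\,S\Big(\frac N{\ell_1\ell_2}\Big)S\Big(\frac{N\ell_1}{\ell_2}\Big).
\]
Here $\ell_1\ell_2\ll N$. By \eqref{triv}, the product of the two sums $S$ is $\lle\min(\sqrt C/\ell_1,N/\ell_2)$. This is at most $\sqrt F$ if $\ell_1>K_1$ or $\ell_2>K_2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cauchy}
S(N)^2\lle F^{\frac12}+\frac{q_1}N\Big(\frac h{r_2}\Big)^{\frac12}\big(\E|\Psi^\flat|^2\big)^{\frac12}.
\end{equation}

\subsection{The mean square of $\Psi^\flat$}

Let $m_2$ be the largest divisor of $q_1$ not exceeding $r_2^2$, and let $m_1=q_1/m_2$. Then
\begin{equation}\label{split}
r_2^2/P\le m_2\le r_2^2,\qquad m_1\ge J.
\end{equation}
Let $m_1\Lambda$ be the lattice between $L_1$ and $L_2$ of index $m_1$ in $L_1$. Then $L_1=\Lambda_{\eta_1}$ and $L_2=m_1\Lambda_{\eta_2}$, for lines $\eta_i$ modulo $m_i$. After rescaling, $(L_1,L_2)\mapsto(\Lambda,\eta_1,\eta_2)$ is a $G$-equivariant injection. Its image has probability $\psi(q_1)/(\psi(m_1)\psi(m_2))\gg C^{-\epsilon}$. For an upper bound we may therefore let $\Lambda,\eta_1,\eta_2$ be independent.

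By a Fourier expansion, $\Phi\binom uv$ is an absolutely convergent combination of products $\beta_1(u)\beta_2(v)$, with $\beta_i$ as in Section \ref{secmatrix}. Fix one product, and fix $j_1,j_2$. Let $A=\mathcal M_{J,m_1}$ and $B=\mathcal M_{J,m_2}$ be formed from the data
\[
(s,\nu,\beta,Y)=(1,1,\beta_1,Y_1)\quad\text{and}\quad(r,\chi^2,\beta_2,Y_2)
\]
respectively, where $Y_1=j_1$ and $Y_2=j_2\sqrt C/N$. We have $C^{-\epsilon}\le Y_i\le\sqrt J$. Up to a phase, the corresponding part of $\Psi^\flat$ is $(Y_1Y_2)^{-1}Z$, where
\[
Z=\sum_{\xi,\zeta\in\mathbb P^1(\Z/J\Z)}w_x(\xi,\zeta)A_{\xi,\eta_1}B_{\zeta,\eta_2}.
\]
To see this, sort $u/j_1$ and $v/j_2$ by their lines modulo $J$. The sums \eqref{entry} also contain the constants $\theta_0$, and vectors divisible by primes $p\mid J$. These contribute nothing to $Z$, by \eqref{zero} or because $\nu$ vanishes.

Put $\rho_A=AA^*/\psi(m_1)$ and $\rho_B=BB^*/\psi(m_2)$. For fixed $\Lambda$,
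\[
\E_{x,\eta_1,\eta_2}|Z|^2=\sum_{\xi,\xi',\zeta,\zeta'}\rho_A(\xi,\xi')\rho_B(\zeta,\zeta')\prod_{p\mid J}\mathcal K_p(\xi,\xi';\zeta,\zeta').
\]
For $d\mid h$, let $\tr_d$ denote the partial trace over the lines modulo $d$. Expanding the product by Lemma \ref{local}, we get
\begin{equation}\label{expand}
\E|Z|^2\lle r_2\sum_{d\mid h}\Big(\frac hd\Big)^{\frac12}\big(\E\|\tr_d\rho_A\|^2\big)^{\frac12}\big(\E\|\tr_d\rho_B\|^2\big)^{\frac12}.
\end{equation}

For $A$, Lemma \ref{matrix} and \eqref{split} give $\Delta(J,m_1)\lle Pm_1$. Hence
\[
\E\|\tr_d\rho_A\|^2\le\psi(d)\,\E\|\rho_A\|^2\lle PdJ.
\]
For $B$, we have $\tr_d\rho_B=\mathcal M\mathcal M^*/\psi(m_2)$ with $\mathcal M=\mathcal M_{J/d,\,dm_2}$. By \eqref{split}, both $dm_2$ and $r^{2/3}(Jm_2)^{1/3}=r(q_2r_2m_2)^{1/3}$ are at most $J$. Lemma \ref{matrix} gives $\Delta(J/d,dm_2)\lle PJ$, so
\[
\E\|\tr_d\rho_B\|^2\lle PJ^2/m_2\le P^2hJ.
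\]
Thus \eqref{expand} yields $\E|Z|^2\lle P^2r_2hJ$. The sum of $(Y_1Y_2)^{-1}$ over $j_1,j_2$ is $\lle N/\sqrt C$. Inserting these bounds in \eqref{cauchy}, we find
\[
S(N)^2\lle F^{\frac12}+Pq_1h\,(J/C)^{\frac12}\ll PF^{\frac12}.
\]
This is \eqref{goal}.

\subsection{Proof of Lemma \ref{local}}\label{seclocal}

In case (i), up to phases on rows and columns, the matrix $w_x(\xi,\zeta)$ is block diagonal with blocks $(\chi_p(j-i))_{i,j\bmod p}$. Its norm is $\sqrt p$, so that of $\mathcal K_p$ is $p$. In the other cases we may assume that $p$ is large. We treat them together, with $\chi_p=1$ in case (iii).

\subsubsection{Representations of $PGL_2(\Fp)$}

Let $\sigma$ be irreducible of dimension greater than $1$. The orthogonal complement of the $\bn$-fixed vectors has an orthonormal basis $(\delta_x)_{x\in\Fp^\times}$, with $\bn(b)\delta_x=e(bx/p)\delta_x$ and $\ba(y)\delta_x=\delta_{x/y}$. For a character $\mu$, the $\mu$-eigenspace of $\ba(\Fp^\times)$ is spanned by
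\[
\mathbf e_\mu=(p-1)^{-\frac12}\sum_x\mu(x)\delta_x
\]
and at most two $\bn$-fixed vectors. Let $w_0=\sm0110$. The character table provides a quadratic \'etale algebra $\mathbb L/\Fp$, and a character $\eta$ of $\mathbb L^\times/\Fp^\times$, such that
\[
\langle\ba(s)w_0\delta_1,\delta_1\rangle=\frac1p\sum_be\Big(\frac{-b}p\Big)\tr\sigma\sm0s1b=\pm\frac{K_\sigma(-s)}{\sqrt p},
\]
where
\[
K_\sigma(s)=\frac1{\sqrt p}\sum_{z\in\mathbb L,\ \Nm z=s}\eta(z)e\Big(\frac{\Tr z}p\Big).
\]
Here $\eta$ is trivial only for the Steinberg representation. Put $h_y=\sm1{y-1}1{-1}=\bn(1)\ba(y)w_0\bn(-1)$. It follows that
\begin{equation}\label{coeff}
\langle h_y\mathbf e_\mu,\mathbf e_1\rangle=\frac{\pm1}{(p-1)\sqrt p}\sum_{x_3,x_4\ne0}\mu(x_4)\,e\Big(\frac{x_3+x_4}p\Big)K_\sigma(x_3x_4y).
\end{equation}
For $\sigma=\sigma_p$ we may take $e_0=\mathbf e_1$, and $w_0e_0=\pm e_0$. In particular $\omega(g)=O(1/p)$ whenever $g$ has exactly one zero entry.

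\subsubsection{The diagonal blocks}

In case (iii), Schur orthogonality shows that the entries of $\mathcal K_p$ are $\frac p{\dim\sigma_p}\omega\big(\binom\xi\zeta\binom{\xi'}{\zeta'}^{-1}\big)$, or $0$ if one of the two matrices is singular. In both cases, the entries with $\xi=\xi'$ and $\zeta=\zeta'$ are $1+O(1/p)$ if $\xi\ne\zeta$, and $0$ otherwise. After subtracting $1$ from each entry, this block has norm $O(1)$. There are $O(p^3)$ entries for which exactly one of $\xi=\xi'$ and $\zeta=\zeta'$ holds. Each is $O(1/p)$, so together they contribute $O(\sqrt p)$.

\subsubsection{The main block}

When $\xi\ne\xi'$ and $\zeta\ne\zeta'$, the entry has the form $\mathfrak k\big(\binom\xi{\xi'}\binom\zeta{\zeta'}^{-1}\big)$, for a function $\mathfrak k$ on $PGL_2(\Fp)$. We have $\mathfrak k\sm abcd=0$ if $bc=0$. Otherwise, in cases (ii) and (iii) respectively, it equals
\[
\frac{\chi_p(-b/c)}{p+1}\sum_z\chi_p\big(z(cz+d)\big)\overline{\chi_p}(az+b),\qquad\frac p{\dim\sigma_p}\,\omega\sm a{bc-ad}1{-d}.
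\]
The norm of the block is $(p-1)^{-1}$ times the largest operator norm of $\sum_g\mathfrak k(g)\sigma(g)$, as $\sigma$ runs over the irreducible representations.

We have $\mathfrak k(\ba(y)g\ba(y'))=\mu(y')\mathfrak k(g)$, where $\mu=\overline{\chi_p}^{\,2}$. The $p-1$ elements with $a=d=0$ have $\mathfrak k\ll1$. The $(p-1)^2$ elements with $d=0$ and $a\neq0$ have $\mathfrak k\ll p^{-1/2}$. Both sets are acceptable. The remaining double cosets of the torus have $(p-1)^2$ elements each, and are represented by $g_y=h_yw_0$ with $y\in\Fp^\times$. It therefore suffices to show that
\begin{equation}\label{sixj}
\sum_y\mathfrak k(g_y)\,\langle h_y\mathbf v,\mathbf v'\rangle\ll p^{-\frac12},
\end{equation}
where $\mathbf v,\mathbf v'\in\sigma$ are unit eigenvectors of the torus with characters $\mu$ and $1$.

In case (ii), the substitution $z=1/(1+s_1)$ gives
\[
\mathfrak k(g_y)=\frac1{p+1}\sum_{s_1s_2=y}\overline{\chi_p}(1+s_1)\overline{\chi_p}(1+s_2),
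\]
and we expand both factors in additive characters. In case (iii) we have $\mathfrak k(g_y)=\pm\frac p{\dim\sigma_p}\omega(h_{1/y})$, and we apply \eqref{coeff}. Either way,
\begin{equation}\label{kform}
\mathfrak k(g_y)=\frac{c_p}{p^2}\sum_{\substack{x_1,x_2\in\Fp^\times,\ z\in\mathbb L_0^\times\\x_1x_2=y\Nm z}}\eta_0(z)\,e\Big(\frac{x_1+x_2+\Tr z}p\Big),\qquad c_p\ll1.
\end{equation}
In case (ii), $\mathbb L_0=\Fp^2$ and $\eta_0=(\chi_p,\chi_p)$. In case (iii), these are the data attached to $\sigma_p$, which is not the Steinberg representation. In both cases, the two characters into which $\eta_0$ splits over $\mathbb F_{p^2}$ differ from $1$ and $\overline\mu$.

By \eqref{kform}, every multiplicative Fourier coefficient $\sum_y\mathfrak k(g_y)\mu'(y)$ is $c_pp^{-2}$ times a product of Gauss sums. It is $O(1)$, and it is $O(1/p)$ when $\mu'$ is trivial. If $\mathbf v'$ is $\bn$-fixed, the inner product in \eqref{sixj} does not depend on $y$, and \eqref{sixj} follows. This includes all one-dimensional $\sigma$. If $\mathbf v$ is $\bn$-fixed and $\mathbf v'=\mathbf e_1$, the inner product is $\overline\mu(y)\langle w_0\mathbf v,\bn(-1)\mathbf e_1\rangle$. The second factor is $O(p^{-1/2})$, since $w_0\mathbf v$ is an eigenvector of the torus. Again \eqref{sixj} follows.

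Finally let $\mathbf v=\mathbf e_\mu$ and $\mathbf v'=\mathbf e_1$. By \eqref{coeff} and \eqref{kform}, the sum in \eqref{sixj} is $\ll p^{-1}|\sum_{s\ne0}K_\sigma(s)\mathcal H(s)|$, where
\[
\mathcal H(s)=p^{-\frac52}\sum_{x_1x_2x_3x_4=s\Nm z}\mu(x_4)\eta_0(z)\,e\Big(\frac{x_1+x_2+x_3+x_4+\Tr z}p\Big).
\]
These are hypergeometric sums of types $(2,0)$ and $(4,2)$. The remark after \eqref{kform} says that the two lists of characters of $\mathcal H$ are disjoint. By Katz \cite[Theorem 8.4.2]{kat2}, $K_\sigma$ and $\mathcal H$ are, up to sign, trace functions of lisse sheaves on $\mathbb G_m$. These sheaves are geometrically irreducible, pure of weight $0$, have total Swan conductor $1$, and have ranks $2$ and $4$. When an algebra is a field, the sheaf becomes hypergeometric over $\mathbb F_{p^2}$ and has the same properties (compare \cite[Section 8.8]{kat1}). As the ranks differ, the tensor product has no geometric coinvariants. Deligne's theorem \cite{del} gives $\sum_sK_\sigma(s)\mathcal H(s)\ll\sqrt p$, which proves \eqref{sixj}. \qed

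\section{Proof of Theorem \ref{engine}(b)}

Put $E=(C/F)^{1/2}=r_1^{1/2}r_2T/M$.

\subsection{Thickening the period}

Fix smooth $V,W_0\ge0$, supported in $[\frac12,2]$ and $[-\frac12,\frac12]$ respectively, with $V(1)=W_0(0)=1$. If $|t|$ is large, we may assume that $M/\sqrt T$ is smaller than a suitable constant, and we put
\[
x_0=-t/2\pi,\qquad W(y)=M^{\frac12}W_0(M(y-1)).
\]
If $t$ is bounded, we take $M=x_0=1$ and $W(y)=W_0(y-1)e(-y)y^{-it}$. By stationary phase, the function
\[
V_1(x)=\Big(\frac TM\Big)^{\frac12}\int_0^\infty W(y)e(x_0y)y^{it}\,V\Big(\frac xy\Big)\frac{dy}y
\]
satisfies the hypotheses of Lemma \ref{afe}. By \eqref{triv}, it suffices to bound $S=S_{V_1}(N)$ for $E\le N\le C^{1/2+\epsilon}$.

Let $\alpha_j=\sm1j0r$. The Fourier expansion gives $|S|=(T/(Mr))^{1/2}|\mathcal L(\phi_W)|$, where
\[
\mathcal L(\phi)=\sum_{j\bmod r}\overline\chi(j)\int_0^\infty\phi\big(\alpha_j\ba(y)\bn(x_0)\big)\,y^{it}\,V\Big(\frac r{Ny}\Big)\frac{dy}y .
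\]
Apply the one-dimensional Sobolev inequality in each variable to $\mathcal L(\bar\bn(z)\ba(e^u)\phi_W)$, on the box $0\le u\le M^{-1}$, $0\le z\le M^{-2}$. This brings in the four vectors
\[
\phi_W,\quad M^{-1}H\phi_W,\quad M^{-2}\bar N\phi_W,\quad M^{-3}\bar NH\phi_W,
\]
all of which have $\E|\phi|^2\lle1$ by \eqref{norm}. The points $\ba(y)\bn(x_0)\bar\bn(z)\ba(e^u)$ lie in
\[
\mathcal R=\big\{\ba(y)\bn(x)\bar\bn(z):\ y\asymp r/N,\ \ |\log(x/x_0)|\le M^{-1},\ \ |z|\le3M^{-2}\big\}.
\]
In these coordinates Haar measure is $\frac{dy}y\,dx\,dz$, so $\vol\mathcal R\asymp T/M^3$. For one of the four vectors $\phi$, and some function $\vartheta$ supported on $\mathcal R$ with $|\vartheta|\le1$, we obtain
\[
\mathcal L(\phi_W)\ll\frac1{\vol\mathcal R}\Big|\sum_j\overline\chi(j)\int_G\phi(\alpha_jg)\vartheta(g)\,dg\Big|.
\]

In what follows we may assume $q\ge2$, since a form of level $1$ is also invariant at the least prime not dividing $r$. Fold the integral onto $\Gamma_0(qr_1)\backslash G$, apply the Cauchy--Schwarz inequality and unfold again. This gives
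\begin{equation}\label{overlap}
|S|^2\lle\frac Fr\sum_{\gamma\in G}|\mathfrak w(\gamma)|\,\mathfrak v(\gamma),
\end{equation}
where
\[
\mathfrak w(\gamma)=\sum_{\substack{j,j'\bmod r\\\alpha_{j'}\gamma\alpha_j^{-1}\in\Gamma_0(qr_1)}}\overline\chi(j)\chi(j'),\qquad\mathfrak v(\gamma)=\frac{\vol(\mathcal R\cap\gamma^{-1}\mathcal R)}{\vol\mathcal R}.
\]
The nebentypus has dropped out, because its value at $\alpha_{j'}\gamma\alpha_j^{-1}$ depends only on $\gamma$. It remains to show that the sum in \eqref{overlap} is $\lle r(1+E/F)$.

\subsection{The arithmetic weight}

Write $\gamma=r_2^{-1}\sm abcd$. Then
\[
\alpha_{j'}\gamma\alpha_j^{-1}=\frac1{r_2}\begin{pmatrix}a+j'c&(b+j'd-ja-jj'c)/r\\rc&d-jc\end{pmatrix}.
\]
So $\mathfrak w(\gamma)=0$ unless $a,b,c,d$ are integers with $q\mid c$ and $ad-bc=r_2^2$. The sum $\mathfrak w$ factors over the primes $p\mid r$. For $p\mid r_2$, there is at most one pair $(j,j')$ if $p\nmid c$. If $p\mid c$, then $p$ must divide $a,b,d$, and there are at most $p$ pairs. For $p\mid r_1$, the local factor is $\sum_{j'}\chi_p(j'(a+j'c))\overline{\chi_p}(b+j'd)$. By Weil's bound this is $O(\sqrt p)$, unless $p\mid ad$ or $p\mid(b,c)$. Hence
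\begin{equation}\label{wbound}
\mathfrak w(\gamma)\lle\min\big(r,\ r_1^{\frac12}(b,c,r)(ad,r_1)\big).
\end{equation}

\subsection{The archimedean weight}

Suppose that $g$ and $\gamma g$ lie in $\mathcal R$, with coordinates $(y,x,z)$ and $(y',x',z')$. Put $X=xy$ and $\beta=bc/r_2^2$. Matrix multiplication gives
\[
y'=\frac{r_2^2y}{(cX+d)^2},\qquad\varrho:=x(z'-z)=\frac{cX}{cX+d},
\]
and
\[
\varsigma:=\frac{x'}x-1=2\beta+\frac{acX+bd/X}{r_2^2}.
\]
From these we get the identities
\[
\beta=\varrho\varsigma-\varrho^2(1+\varsigma),\qquad\Big(X\frac{d\varsigma}{dX}\Big)^2=\varsigma^2-4\beta(1+\varsigma).
\]
We have $\varrho\ll T/M^2$, $\varsigma\ll1/M$ and $1+\varsigma\asymp1$. The first identity shows that $\beta\ll T^2/M^4$. If $|\beta|$ exceeds a large multiple of $M^{-2}$, the second shows that $|X\,d\varsigma/dX|\gg|\beta|^{1/2}$. Since $\varsigma$ has $O(1)$ intervals of monotonicity, integrating over $y$ first gives
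\begin{equation}\label{vbound}
\mathfrak v(\gamma)\ll\min\big(1,M^{-1}|\beta|^{-\frac12}\big).
\end{equation}

\subsection{Summation over $\gamma$}

\subsubsection{The case $bc\neq0$}

Write $bc=qn$, so that $0<|n|\ll n_0:=r_2^2T^2/(qM^4)$. Since $ad=qn+r_2^2\ne0$, each $n$ comes from $\lle1$ matrices. Fix the coprime integers $e_1=(n,r)$ and $e_2=(qn+r_2^2,r_1)$. Then $n$ lies in one class modulo $e_1e_2$. The first positive and first negative members of this class contribute $\lle r$. By \eqref{wbound} and \eqref{vbound}, the others contribute
\[
\lle r_1^{\frac12}e_1e_2\cdot\frac{r_2}{M\sqrt q}\cdot\frac{\sqrt{n_0}}{e_1e_2}=\frac{r_1^{1/2}r_2^2T}{qM^3}=\frac{rE}F .
\]

\subsubsection{The case $bc=0$}

Here $ad=r_2^2$, which leaves $\lle1$ choices of $(a,d)$. The conditions $y'\asymp y$ and $1+\varsigma\asymp1$ force $|a|\asymp|d|\asymp r_2$. Recall that $|X|\asymp rT/N$ and $\varsigma\ll1/M$. The diagonal matrices contribute $\lle r$. If $c=0$ and $b\ne0$, then $b\ll r_2rT/(MN)$, and \eqref{wbound} gives a contribution $\lle rE/N\le r$. If $b=0$ and $c\ne0$, then $q\mid c$ and $c\ll r_2N/(MrT)$. The contribution is $\lle r_1^{1/2}r_2N/(qMrT)\lle r$. This completes the proof. \qed

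\end{document}
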